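# Uniform approximation to successive powers of a real number and the Thue–Siegel principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\widehat\lambda_n(\xi)\le\big(n/2+\tfrac13 n^{3/4}\big)^{-1}$ for every transcendental real number $\xi$ and all large $n$. The best previous bound, due to Poëls and Roy, has a second term of order $n^{1/2}$. An explicit form of our result improves their bounds for every $n\ge100$. We also show that $\liminf_{n\to\infty}n\widehat\lambda_n(\xi)\le 25/13<2$ for every transcendental real $\xi$.

## 1. Introduction

Let $\xi$ be a transcendental real number. The exponent $\widehat\lambda_n(\xi)$ is the supremum of the $\lambda$ such that
$$|x_0|\le X,\qquad \max_{1\le i\le n}|x_0\xi^i-x_i|\le X^{-\lambda}$$
has a nonzero integer solution for all large $X$. The exponent $w_n(\xi)$ (respectively $\widehat w_n(\xi)$) is the supremum of the $w$ such that, for arbitrarily large $X$ (respectively all large $X$), some nonzero $P\in\mathbb Z[T]$ of degree at most $n$ and height at most $X$ satisfies $|P(\xi)|\le X^{-w}$. Dirichlet's theorem gives $\widehat\lambda_n\ge1/n$ and $w_n\ge\widehat w_n\ge n$.

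### Known results

Davenport and Schmidt [DS] proved $\widehat\lambda_n\le1/\lfloor n/2\rfloor$, and Laurent [L] improved this to $1/\lceil n/2\rceil$. Schleischitz [S1, Theorem 2.1] proved that
$$\frac1{\widehat\lambda_{j+k-1}(\xi)}\ \ge\ \min\{w_j(\xi),\widehat w_k(\xi)\}\qquad(j,k\ge1).\tag{1.1}$$
For even $n$ he deduced an upper bound for $\widehat\lambda_n$ of roughly $2/n-4/n^3$. Later refinements by Schleischitz [S2, S3] and Badziahin [Ba] have the form $1/\widehat\lambda_n\ge n/2+c_n$ with $c_n<1$.

The best known general bound is that of Poëls and Roy [PR, Theorem 1.1]:
$$\frac1{\widehat\lambda_n(\xi)}\ \ge\ \frac n2+\frac{1-\log2}{2}\sqrt n+\frac13\qquad(n\ge2).\tag{1.2}$$
It is still the bound used in the recent paper [DK]. For small $n$, Theorems 1.2 and 1.3 of [PR] give better lower bounds for $1/\widehat\lambda_n$, all smaller than $n/2+2$.

### New results

**Theorem 1.** *For every $n\ge10$ and every transcendental real $\xi$,*
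$$\frac1{\widehat\lambda_n(\xi)}\ge\frac n2+t_n,\qquad t_n=\max\left\{\min\Big\{\frac n{50},\frac{\sqrt{2n}}3\Big\},\ \min\Big\{\frac n{5000},\frac{n^{3/4}}3\Big\}\right\}.$$

We have $t_n\ge n^{3/4}/105$ for all $n\ge 10$, and $t_n=n^{3/4}/3$ for $n\ge10^{13}$. For every $n\ge100$, Theorem 1 is stronger than all the numerical bounds recalled above.

Let $\tau_{n+1}(\xi)$ be the supremum of the $\tau$ such that $|\xi-\alpha|\le H(\alpha)^{-\tau}$ for infinitely many algebraic integers $\alpha$ of degree at most $n+1$, where $H$ is the naive height. The inequality $\tau_{n+1}\ge1+1/\widehat\lambda_n$ of [DS] now gives
$$\tau_{n+1}(\xi)\ge n/2+1+t_n .$$

We do not improve the leading term $n/2$ uniformly in $n$ and $\xi$. The next theorem improves it when $w_n(\xi)=O(n)$, and, for every $\xi$, in at least one of the degrees $n$ and $2n$.

**Theorem 2.** *Let $n\ge10$ and let $\xi$ be a transcendental real number.*

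*(a) If $w_n(\xi)\le Kn$, then $1/\widehat\lambda_n(\xi)\ge n/2+n/(50\sqrt K)$.*

*(b) Either $\widehat\lambda_n(\xi)\le 25/(13n)$ or $\widehat\lambda_{2n}(\xi)\le5/(7n)$. In particular, $\liminf_{n\to\infty} n\widehat\lambda_n(\xi)\le25/13$.*

### Method

Suppose that $1/\widehat\lambda_n<n/2+t$, with $t$ small compared with $n$. We construct irreducible polynomials $D_i$ of degree $n/2+O(t)$ that are very small at $\xi$. We apply $D_i$, as a linear recurrence operator, to a simultaneous approximation which it just fails to annihilate. The result is such a good approximation that it satisfies a short recurrence. This produces irreducible polynomials $B_i$ of degree $O(t^2/n)$ that are very small at $\xi$.

When $B_i\ne B_{i+1}$, their roots give two exceptionally good approximations to one root of $D_{i+1}$. The Thue–Siegel principle then forces $\deg B_i\cdot\deg B_{i+1}\gg n$, and hence $t\gg n^{3/4}$. Apart from classical facts, the only result we use is (1.1).

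## 2. Preliminaries

Outside Section 3, $\xi$ and $n$ are fixed and all polynomials have degree at most $n$. Implied constants depend only on $\xi$, $n$ and the parameter $t$ of Section 4.

We write $\|\cdot\|$ for the maximum norm, and $V_k$ for the space of rational polynomials of degree at most $k$, with $V_{-1}=0$. *Irreducible* means nonconstant, irreducible in $\mathbb Z[T]$, and with positive leading coefficient.

For nonzero $P\in\mathbb Z[T]$, let $m(P)\ge0$ be the logarithm of the Mahler measure, and put
$$v(P)=m(P)-\log|P(\xi)|.$$
Both $m$ and $v$ are additive on products, and $m(P)=\log\|P\|+O(1)$.

We use two classical estimates, which come from the resultant and the discriminant (see [BS, Lemma 3.1] and [Bu, Appendix A]). If $P$ and $Q$ are coprime, then
$$\min\{v(P),v(Q)\}\le m(P)\deg Q+m(Q)\deg P+O(1).\tag{2.1}$$
If $P$ is irreducible, it has a complex root $\beta$ with
$$\min\{1,|\xi-\beta|\}\ll\exp\big((\deg P-1)m(P)-v(P)\big).\tag{2.2}$$

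A *point of degree $k$*, where $1\le k\le n$, is a nonzero vector $x=(x_0,\dots,x_k)\in\mathbb Z^{k+1}$. We regard it as the linear form on polynomials of degree at most $k$ given by $x(T^i)=x_i$. Put
$$L(x)=\max_{0\le i<k}|x_{i+1}-\xi x_i|\asymp\max_{1\le i\le k}|x_i-\xi^ix_0| .$$
Then $\|x\|\ll|x_0|+L(x)$, and
$$x(P)=x_0P(\xi)+O(\|P\|L(x)).\tag{2.3}$$
Consequently, for nonzero $P\in\mathbb Z[T]$,
$$x(P)=0\ \Longrightarrow\ \log\|x\|\le v(P)+\log L(x)+O(1).\tag{2.4}$$

If $P\in\mathbb Z[T]$ has degree $d<k$, let $Px\in\mathbb Z^{k-d+1}$ be the form $Q\mapsto x(PQ)$ on $V_{k-d}$. Then
$$L(Px)\ll\|P\|L(x),\qquad\|Px\|\ll|P(\xi)|\,\|x\|+\|P\|L(x).\tag{2.5}$$

Finally, consider a matrix with at most $n+1$ columns whose rows $y_1,\dots,y_\rho$ satisfy $\|y_j\|\ll c_j\|x\|$ and $L(y_j)\ll c_jL(x)$. Its $\rho\times\rho$ minors are
$$\ll c_1\cdots c_\rho\,\|x\|L(x)^{\rho-1}.\tag{2.6}$$
To see this, subtract from each column after the first $\xi$ times the preceding original column.

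The *rank* of a point $x$ of degree $k$ is the least $\rho$ for which some nonzero $A\in V_\rho$ satisfies $x(AV_{k-\rho})=0$. Any such $A$ that is primitive in $\mathbb Z[T]$ is called an *annihilator* of $x$. Counting equations gives $1\le\rho\le k/2+1$. By minimality, for $1\le j\le\rho$,
$$\text{the forms }P\mapsto x(T^iP)\ \ (0\le i<j)\text{ are linearly independent on }V_{k-j+1}.\tag{2.7}$$

The first lemma is in substance due to Davenport and Schmidt [DS]; see also [L] and [PR, Section 3].

**Lemma 2.1.** *Let $x$ be a point of degree $k$ and rank $\rho$, with annihilator $A$. If $L(x)\ll e^{-E}$, then*
$$\rho E+(k+2-2\rho)\,m(A)\le\min\{\log\|x\|+E,\ v(A)\}+O(1).$$

*Proof.* Put $\kappa=k+2-2\rho\ge0$. The $\rho$ forms in (2.7) with $j=\rho$ are defined on a space of dimension $\rho+\kappa$. They vanish on the $\kappa$ polynomials $A,TA,\dots,T^{\kappa-1}A$, which therefore span their common kernel.

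The maximal minors of the coefficient matrix of these polynomials have greatest common divisor $1$, because the rows remain independent modulo every prime. By homogeneity and compactness, the largest of them in absolute value is $\gg\|A\|^\kappa$.

By duality of Plücker coordinates, the maximal minors of the matrix of the $\rho$ forms are, up to signs, a common nonzero integer multiple of these minors. Hence (2.6) gives
$$\kappa\, m(A)\le\log\|x\|+(\rho-1)\log L(x)+O(1).$$
This also holds when $\kappa=0$, since the determinant of the forms is then a nonzero integer. The first bound follows. The second follows from (2.4), since $x(A)=0$. ∎

**Lemma 2.2.** *Let $D$ be irreducible of degree $d$, with $2\le d<n$. Let $x$ be a point of degree $n$ with $Dx=0$ and $L(x)\le e^{-h}$. Then, for a constant $C_0=C_0(n,\xi)$,*
$$dh+(n+2-2d)\,m(D)\le v(D)+C_0 .$$

*Proof.* Let $\alpha$ be a root of $D$. Since $Dx=0$, the point $x$ induces a nonzero $\mathbb Q$-linear form on the field $K=\mathbb Q(\alpha)$, with $x(\alpha^i)=x_i$ for $0\le i\le n$. The pairing $(y,y')\mapsto x(yy')$ on $K$ is nondegenerate.

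Suppose first that $2d\le n+2$. If $\rho<d$, then $n-\rho\ge d-1$, so $V_{n-\rho}$ maps onto $K$. Thus no nonzero $A\in V_\rho$ satisfies $x(AV_{n-\rho})=0$. So $x$ has rank $d$ and annihilator $D$, and Lemma 2.1 applies.

Now suppose that $2d>n+2$, and write $D=\sum c_lT^l$. Put $\theta_j=\alpha^j$ for $0\le j\le n-d+1$. For the remaining $2d-n-2$ indices $j\le d-1$, put
$$\theta_j=\sum_{l\ge d-j}c_l\alpha^{l+j-d}=-\sum_{l<d-j}c_l\alpha^{l+j-d}.$$
Each $\theta_j$ is a polynomial of degree exactly $j$ in $\alpha$, so $\theta_0,\dots,\theta_{d-1}$ is a basis of $K$. The matrix with rows $y_j=(x(\alpha^i\theta_j))_{0\le i<d}$ is therefore nonsingular.

For $j\le n-d+1$, the row $y_j$ consists of consecutive coordinates of $x$. For the other $j$,
$$x(\alpha^i\theta_j)=\sum_{l\ge d-j}c_lx_{i+j+l-d}\quad\text{if }i+j\le n,$$
$$x(\alpha^i\theta_j)=-\sum_{l<d-j}c_lx_{i+j+l-d}\quad\text{if }i+j\ge d.$$
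Since $d<n$, any two consecutive entries are given by the same formula. Hence these rows are integral, with $\|y_j\|\ll\|D\|\,\|x\|$ and $L(y_j)\ll\|D\|L(x)$.

The determinant is a nonzero integer, so (2.6) gives $1\ll\|D\|^{2d-n-2}\|x\|L(x)^{d-1}$. Now apply (2.4) with $P=D$. ∎

## 3. A Thue–Siegel inequality

The principle that an algebraic number cannot have two exceptionally good approximations of very different heights goes back to Thue and Siegel; see Bombieri [Bo]. We need a version with good dependence on all three degrees, which applies even when the first approximation has smaller Mahler measure than the number it approximates. The proof combines an interpolation determinant, in the manner of Laurent, with a Wronskian argument of the kind used for Dyson's lemma.

**Proposition 3.1.** *Let $\alpha,\beta_1,\beta_2\in\mathbb C$ be algebraic numbers of degrees $d,\ell_1,\ell_2$, with $\ell_1<d$. Let $g,b_1,b_2$ be the logarithmic Mahler measures of their minimal polynomials over $\mathbb Z$. Put $M=d+\ell_1\ell_2$, and let $a,r,s$ be positive integers with*
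$$\ell_2\le s\le d,\qquad a\ge r\ell_1,\qquad s(a+1)>M(r+s-1).\tag{3.1}$$
*If $\nu\ge0$, $|\alpha-\beta_1|\le e^{-\nu}$ and $|\alpha-\beta_2|\le e^{-r\nu}$, then*
$$\tfrac12(r+1)\nu\le(a+s)g+a\ell_2b_1+s\ell_1b_2+Ca,$$
*where $C$ depends only on $d,\ell_1,\ell_2$.*

*Proof.* Let $\mathcal S\subset\mathbb C^2$ consist of the $d$ points $(\alpha',\alpha')$ and the $\ell_1\ell_2$ points $(\beta_1',\beta_2')$, where primes denote arbitrary conjugates over $\mathbb Q$. No $\alpha'$ equals a $\beta_1'$, because their degrees differ. Write $q=(X_q,Y_q)$ for $q\in\mathcal S$.

Consider the matrix with entries
$$\binom ijX_q^{\,i-j}Y_q^{\,k},$$
taken to be $0$ when $i<j$. Its rows are indexed by $(q,j)$ with $q\in\mathcal S$ and $0\le j<r$. Its columns are indexed by $(i,k)$ with $0\le i<a$ and $0\le k<s$.

*Step 1: the rows are linearly independent.* Suppose not. The Galois group of the field generated by all the conjugates permutes the rows, so it acts semilinearly on the space of relations. By Galois descent, there is a nonzero relation $(c_{q,j})$ with $c_{\sigma q,j}=\sigma(c_{q,j})$ for all $\sigma$. Put
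$$f_q(Z)=\sum_{j<r}\frac{c_{q,j}}{(Z-X_q)^{j+1}},\qquad F_k(Z)=\sum_{q\in\mathcal S}Y_q^{\,k}f_q(Z)\quad(0\le k<s).$$
Since $(Z-X)^{-j-1}=\sum_i\binom ijX^{i-j}Z^{-i-1}$ at infinity, the relation says that $F_k=O(Z^{-a-1})$ for every $k$.

The rows belonging to the points $(\beta_1',\beta_2')$ are independent. Indeed, they form the Kronecker product of an $r\ell_1\times a$ confluent Vandermonde matrix and an $\ell_2\times s$ Vandermonde matrix. Hence $f_{(\alpha',\alpha')}\ne0$ for some $\alpha'$, and so, by Galois invariance, for every $\alpha'$.

For $U(Y)=\sum_{k<s}u_kY^k\in\mathbb C[Y]$, the polar part of $\sum u_kF_k$ at $\alpha'$ is $U(\alpha')f_{(\alpha',\alpha')}$. Since $s\le d$, a nonzero $U$ cannot vanish at every $\alpha'$. So $F_0,\dots,F_{s-1}$ are linearly independent. Their Wronskian $W$ is a nonzero rational function that vanishes at infinity to order at least $s(a+1)$.

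Now let $X\in\mathbb C$ be the first coordinate of exactly $e$ points of $\mathcal S$. The function $\sum u_kF_k$ is holomorphic at $X$ whenever $U$ vanishes at the $e$ corresponding second coordinates. So, after a constant change of basis, at most $e$ of the $s$ functions have a pole at $X$, each of order at most $r$. Thus $W$ has a pole of order at most $e(r+s-1)$ at $X$.

Counting the zeros and poles of $W$ gives $s(a+1)\le M(r+s-1)$, contrary to (3.1).

*Step 2: a lower bound.* Let $\Delta$ be a nonzero minor of order $Mr$. Then $\Delta^2$ is a polynomial with integer coefficients in the three sets of conjugates, symmetric in each set. The degree of $\Delta$ is at most $r(a+s)$ in each $\alpha'$, at most $ra\ell_2$ in each $\beta_1'$, and at most $rs\ell_1$ in each $\beta_2'$.

Let $c_0,c_1,c_2>0$ be the leading coefficients of the three minimal polynomials. By the theorem on symmetric functions, the square of the left side below is a positive integer, so
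$$c_0^{\,r(a+s)}c_1^{\,ra\ell_2}c_2^{\,rs\ell_1}|\Delta|\ge1.\tag{3.2}$$

*Step 3: an upper bound.* Write $|z|_+=\max\{1,|z|\}$. The entries of row $(q,j)$ have absolute value at most $2^a|X_q|_+^a|Y_q|_+^s$. From row $((\beta_1,\beta_2),j)$, subtract
$$\sum_{j\le l<r}\binom lj(\beta_1-\alpha)^{l-j}\cdot\text{row}\,((\alpha,\alpha),l).$$
By Taylor's formula, the new entry in column $(i,k)$ is
$$\binom ij\beta_1^{\,i-j}(\beta_2^k-\alpha^k)+\alpha^k\sum_{r\le l\le i}\binom il\binom lj\alpha^{i-l}(\beta_1-\alpha)^{l-j}.$$
We have $|\alpha|_+\le2|\beta_1|_+$ and $|\alpha|_+\le2|\beta_2|_+$. So this entry has absolute value at most $C_1^a|\beta_1|_+^a|\beta_2|_+^s\,e^{-(r-j)\nu}$, where $C_1\ge2$ depends only on $d$. Performing this operation for each $j<r$ gives
$$|\Delta|\le(Mr)!\;C_1^{aMr}\,e^{-\nu r(r+1)/2}\prod_{q\in\mathcal S}|X_q|_+^{ra}|Y_q|_+^{rs}.$$
Combine this with (3.2), take logarithms and divide by $r$. Since $\log (Mr)!\le M^2ra$, the proposition follows. ∎

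## 4. Two sequences of polynomials

Let $n\ge10$, and put
$$N=\frac n2+1,\qquad 0<t\le\frac N{25},\qquad\omega=N+t.$$
Throughout this section we assume
$$1/\widehat\lambda_n(\xi)<n/2+t=\omega-1.\tag{H}$$
Define
$$\mu=N-9t,\qquad\gamma=\frac{96\,t^2}{(N-t)(N-7t)}\le\frac29,\qquad\Lambda=\frac{t^2}{2(N-7t)(1-2\gamma)^2}.$$

By (H), for every large $h$ there is a point $x$ of degree $n$ with
$$\|x\|\le e^{(\omega-1)h},\qquad L(x)\le e^{-h}.$$
We call such a point *$h$-good*.

Apply (1.1) with $j=\lfloor N-t\rfloor$ and $k=n+1-j$. Since $\widehat w_k\ge k\ge\omega-1$, we get $w_j<\omega-1$. Therefore
$$\phi(P):=v(P)-\omega\, m(P)\le O(1)\qquad\text{whenever }\deg P\le N-t.\tag{4.1}$$
The function $\phi$ is additive on products.

### 4.1. Polynomials of degree close to $n/2$

**Lemma 4.1.** *For every large $h$ there is an irreducible $D$ with*
$$N-t<\deg D\le N+3t,\qquad m(D)\le\tfrac23h+O(1),\qquad\phi(D)\ge\tfrac13\omega h-O(1).$$

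*Proof.* Let $x$ be $h$-good, with rank $\rho$ and annihilator $A$. We first show that $\rho\ge N-t$. Otherwise, put $y=\min\{h,m(A)\}$. Lemma 2.1 and (4.1) give
$$\rho h+2(N-\rho)y\le\omega y+O(1).$$
This says that $\rho(h-y)+(N-t-\rho)y\le O(1)$, which is impossible for large $h$.

Put $k=\lfloor N+3t\rfloor$ and $j=n-k+1$. Then $1\le j<N-3t<\rho$. By (2.7), the $j$ forms $P\mapsto x(T^iP)$ with $0\le i<j$ are independent on $V_k$. By (2.3), they are $O(e^{-h})$ on the convex body
$$\mathcal C=\{P\in\mathbb R[T]:\ \deg P\le k,\ \|P\|\le1,\ |P(\xi)|\le e^{-\omega h}\}.$$
So, for a small constant $c>0$, they vanish at all integer points of $ce^h\mathcal C$. The last $j$ successive minima of $\mathcal C$ are therefore $\gg e^h$.

There are $k+1-j=2(N-j)$ other minima, and $\mathcal C$ has volume $\asymp e^{-\omega h}$. By Minkowski's second theorem, the logarithm of the first minimum is at most
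$$\frac{\omega-j}{2(N-j)}\,h+O(1)=\Big(\frac12+\frac t{2(N-j)}\Big)h+O(1)\le\frac23h+O(1).$$
Hence some nonzero $P\in\mathbb Z[T]$ of degree at most $k$ satisfies
$$m(P)\le\tfrac23h+O(1),\qquad-\log|P(\xi)|\ge(\omega-\tfrac23)h-O(1).$$
These inequalities give $\phi(P)\ge\omega h/3-O(1)$.

By (4.1), $P$ has an irreducible factor $D$ of degree greater than $N-t$. The cofactor has degree less than $4t\le N-t$, so (4.1) also gives $\phi(D)\ge\phi(P)-O(1)$. Finally, $m(D)\le m(P)$. ∎

Choose $D_1$ from Lemma 4.1 with $h$ large. Given $D_i$, obtain $D_{i+1}$ by applying the lemma with $h=3\phi(D_i)/\omega+C'$, where $C'$ is a sufficiently large constant. Write
$$d_i=\deg D_i=N+\delta_i,\qquad g_i=m(D_i),\qquad p_i=v(D_i).$$
Then $-t<\delta_i\le3t$, and
$$\phi(D_{i+1})\ge\phi(D_i)+1,\qquad\omega g_{i+1}\le2\phi(D_i)+O(1).$$
In particular, the $D_i$ are distinct, and both $g_i$ and $p_i$ tend to infinity. Also $\omega g_i\le2\phi(D_i)+O(1)$. Since $\phi(D_i)=p_i-\omega g_i$, we have $p_i/3-O(1)\le\phi(D_i)\le p_i$, and
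$$\omega g_i\le\tfrac23p_i+O(1),\qquad\omega g_{i+1}\le2p_i+O(1),\qquad p_i\le3p_{i+1}+O(1).\tag{4.2}$$

From now on $i$ is large, and $o(1)$ refers to $i\to\infty$.

### 4.2. Polynomials of small degree

In this subsection we omit the index $i$ where possible. With $C_0$ as in Lemma 2.2, define
$$h=h_i=\max\Big\{\frac p\omega,\ \frac{p+2\delta g+C_0+1}d\Big\},\qquad u=\omega h-p\ge0.$$
By (4.2), $g\le\frac23h+O(1)$.

Let $x$ be $h$-good. Since $n+2-2d=-2\delta$, Lemma 2.2 shows that $z=Dx$ is nonzero. It is a point of degree $n-d\ge1$, and (2.5) gives
$$L(z)\ll e^{-(h-g)},\qquad\|z\|\ll e^{u-(h-g)}.$$
As $\|z\|\ge1$, we have $u\ge h/3-O(1)>0$. So $h$ equals the second term in the maximum, and
$$u=th-\delta(h-2g)+O(1)\le2th+O(1).\tag{4.3}$$
The last inequality uses $-t<\delta\le3t$ and $-h/3-O(1)\le h-2g\le h$. Together with (4.2), it yields
$$(N-t)h_i-O(1)\le p_i\le\omega h_i,\qquad g_{i+1}\le2h_i+O(1),\qquad h_i\le4h_{i+1}.\tag{4.4}$$

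Let $\rho$ be the rank of $z$, let $A$ be an annihilator of $z$, and put
$$\kappa=N-\delta-2\rho\ge0,\qquad U=\min\{u,v(A)\}.$$
Lemma 2.1 with $E=h-g$ gives the key inequality
$$\rho(h-g)+\kappa\,m(A)\le U+O(1).\tag{4.5}$$

**Lemma 4.2.** *We have $\rho\le2t$ and $\kappa\ge N-7t$. Moreover, $A$ has an irreducible factor $B=B_i$ whose degree $\ell=\ell_i$ and measure $b=b_i=m(B)$ satisfy*
$$\frac{\ell h}{24t}\le b\le\frac{2th}{N-7t},\qquad v(B)\ge\frac{\ell h}3+(N-7t)b.\tag{4.6}$$

*Proof.* Since $\deg A\le\rho\le(N+t)/2\le N-t$, inequality (4.1) gives $m(A)\ge U/\omega-O(1)$. Substituting this in (4.5) and using (4.3), we get
$$\frac{\rho h}3\le\frac{t+\delta+2\rho}\omega\,U+O(1)\le\frac{2th(4t+2\rho)}\omega+O(1).$$
Thus $(\omega-12t)\rho\le24t^2+o(1)$. Since $\omega-12t\ge14t$, it follows that $\rho\le7t/4$ for large $i$. Hence $\kappa\ge N-6.5t$, and (4.5) implies
$$\frac{\rho h}3+(N-6.5t)\,m(A)\le\min\{2th,v(A)\}+O(1).$$
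In particular, $A\ne\pm1$ and $m(A)\le2th/(N-7t)$.

The degree, $m$ and $v$ are additive, and $\deg A\le\rho$. So some irreducible factor $B$ of $A$ satisfies
$$\frac{\ell h}3+(N-6.5t)\,b\le v(B)+O(1).$$
By (4.1), $v(B)\le\omega b+O(1)$, and therefore $\ell h\le22.5\,tb+O(1)$. Thus $b\to\infty$, and (4.6) follows for large $i$. ∎

### 4.3. Jumps

Call $i$ a *jump* if $B_i\ne B_{i+1}$. Since $b_i\to\infty$, there are infinitely many jumps.

**Lemma 4.3.** *For every large jump $i$,*
$$\mu b_i\le\ell_ib_{i+1}\qquad\text{and}\qquad g_{i+1}\le\gamma h_{i+1}+O(1).$$

*Proof.* Write $\{j,k\}=\{i,i+1\}$ with $v(B_j)\le v(B_k)$. The two polynomials are coprime and $\ell_k\le2t$. So (2.1) and (4.6) give
$$\frac{\ell_jh_j}3+\mu b_j\le\ell_jb_k+O(1).\tag{4.7}$$
Insert the lower bound for $b_j$ and the upper bound for $b_k$ from (4.6), and divide by $\ell_j$. This gives
$$\frac{N-t}{24t}\,h_j\le\frac{2t}{N-7t}\,h_k+O(1),$$
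that is, $h_j\le\frac\gamma2h_k+O(1)$.

Since $\gamma/2\le1/9$ and $h_i\le4h_{i+1}$, we must have $j=i$. The first assertion now follows from (4.7). The second follows from $g_{i+1}\le2h_i+O(1)$. ∎

**Lemma 4.4.** *For all large $i$, we have $\ell_i\le\Lambda$.*

*Proof.* The sequence $(B_i)$ is constant between jumps, so it suffices to treat an index that immediately follows a large jump. Use the notation of Section 4.2 at that index. By Lemma 4.3,
$$h-2g\ge(1-2\gamma)h-O(1).$$

By (4.3) and (4.4), $u\le p$, so $U\le\min\{v(A),v(D)\}$. The polynomials $A$ and $D$ are coprime, since $\deg A<d$. Thus (2.1) gives $U\le d\,m(A)+\rho g+O(1)$. Combining this with (4.5), we obtain
$$\rho(h-2g)\le2(\delta+\rho)\,m(A)+O(1).\tag{4.8}$$
In particular, $\delta+\rho>0$.

On the other hand, (4.5), the inequality $U\le u$ and the equality in (4.3) give
$$(\delta+\rho)(h-2g)+\kappa\,m(A)\le th+O(1).$$
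Both terms on the left are nonnegative. By the inequality of arithmetic and geometric means, followed by (4.8),
$$t^2h^2+O(h)\ \ge\ 4(\delta+\rho)(h-2g)\,\kappa\,m(A)\ \ge\ 2\rho\kappa(h-2g)^2-O(h).$$
Since $\kappa\ge N-7t$, this gives $\rho\le\Lambda+o(1)$. As $\rho$ is an integer, $\ell\le\rho\le\Lambda$ once the index is large. ∎

## 5. Proofs of the theorems

### Theorem 1: the first minimum

Let $t=\min\{n/50,\sqrt{2n}/3\}$ and suppose that (H) holds. We have $N-7t\ge18N/25$ and $1-2\gamma\ge5/9$. Lemma 4.4 then gives
$$1\le\Lambda\le\frac{9t^2}{4N}\le\frac n{2N}<1,$$
a contradiction.

### Theorem 1: the second minimum

Let $t=\min\{n/5000,\ n^{3/4}/3\}$ and suppose that (H) holds. Then $t\le N/2500$, so
$$\mu\ge2491\,t,\qquad\mu\ge0.9964N,\qquad\gamma<2\cdot10^{-5},\qquad(N-7t)(1-2\gamma)^2\ge0.997N.$$
Since $t^2\le(2N)^{3/2}/9$, we get
$$\Lambda^2\le\frac{2N}{81\cdot0.997^2}\le\frac\mu{40}.$$

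Let $i$ be a large jump, and write
$$\ell=\ell_i,\quad\ell'=\ell_{i+1},\quad b=b_i,\quad b'=b_{i+1},\quad d=d_{i+1},\quad g=g_{i+1},\quad R=b'/b.$$
Lemmas 4.3 and 4.4, together with (4.4) and (4.6), give
$$\ell\ell'\le\frac\mu{40},\qquad R\ge\frac\mu\ell>1,\qquad\ell g\le2\ell h_i+O(1)\le48tb+O(1).\tag{5.1}$$

*The three algebraic numbers.* By (2.2), (4.6) and $\ell,\ell'\le2t$, there are roots $\beta_1$ of $B_i$ and $\beta_2$ of $B_{i+1}$ with
$$|\xi-\beta_1|\le\tfrac12e^{-\mu b},\qquad|\xi-\beta_2|\le\tfrac12e^{-\mu b'}.$$
By (4.4) and Lemma 4.3,
$$p_{i+1}-dg\ge(N-t-2N\gamma)h_{i+1}-O(1)\ge\tfrac12Nh_{i+1},$$
whereas $\mu b'\le2th_{i+1}$ by (4.6). So (2.2) provides a root $\alpha$ of $D_{i+1}$ with $|\xi-\alpha|\le\frac12e^{-\mu b'}$. With $\nu=\mu b$ and $r=\lfloor R\rfloor$, we therefore have
$$|\alpha-\beta_1|\le e^{-\nu},\qquad|\alpha-\beta_2|\le e^{-r\nu}.$$

*The parameters.* Put
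$$M=d+\ell\ell',\qquad s=\Big\lfloor\frac\mu{5\ell}\Big\rfloor,\qquad a=\Big\lfloor\frac{M(r+s)}s\Big\rfloor.$$
Then $\ell<\mu\le d\le M\le\mu+12t+\mu/40\le1.03\mu$. Since $\ell\le2t$, we have $\mu/(5\ell)\ge249$. Using (5.1), we find
$$\ell'\le\frac{0.99\,\mu}{5\ell}\le s\le\min\{d,\ R/5\}.$$
Also $M/s\ge5\ell$, so $a\ge r\ell$. Finally, $s(a+1)>M(r+s)$. Thus (3.1) holds for the degrees $d,\ell,\ell'$. Moreover,
$$a\le\frac{1.03\cdot1.2\cdot5}{0.99}\,R\ell\le6.3R\ell,\qquad a+s\le6.5R\ell.$$

*The contradiction.* Since $(r+1)\nu\ge\mu b'$, Proposition 3.1 gives
$$\tfrac12\mu b'\le6.5R\,\ell g+6.3R\,\ell\ell'b+\tfrac15\mu b'+O(R).$$
Divide by $\mu b'=\mu Rb$ and use (5.1):
$$\frac12\le\frac{6.5\cdot48}{2491}+\frac{6.3}{40}+\frac15+O\Big(\frac1b\Big)\le0.49+O\Big(\frac1b\Big).$$
This is false for large jumps $i$. Theorem 1 is proved. ∎

### Theorem 2

Suppose that (H) holds for some $0<t\le N/25$, and put $k=\lfloor N+3t\rfloor\le n$. As $i$ runs through the jumps, (4.4) and Lemma 4.3 give
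$$\frac{v(D_{i+1})}{m(D_{i+1})}\ge\frac{N-t}\gamma-o(1).$$
These polynomials are distinct and have degree at most $k$. Hence
$$w_k(\xi)+1\ge\frac{(N-t)^2(N-7t)}{96\,t^2}\ge\frac{N^3}{145\,t^2}.\tag{5.2}$$

(a) Necessarily $K\ge1$. Take $t=N/(25\sqrt K)$. If (H) held, then (5.2) would give $Kn+1\ge w_k+1>4KN$, which is false. So $1/\widehat\lambda_n\ge n/2+t$, which proves (a).

(b) Suppose that $\widehat\lambda_n>25/(13n)$. Then (H) holds with $t=N/25$. In this case $k\le0.56n+1.12$, and (5.2) gives $w_k>4N-1>2n$. By (1.1),
$$\frac1{\widehat\lambda_{2n}}\ge\min\{w_k,\widehat w_{2n-k+1}\}\ge\min\{2n,\ 1.44n-0.12\}\ge\frac{7n}5.$$
Since $10/7<25/13$, the assertion about the lower limit follows. ∎
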